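\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Remarks on Notation and Conventions}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sB}{\mathcal B}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sT}{\mathcal T}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\car}{M_{2^\infty}}
\newcommand{\nor}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[Cuntz families and finite presentations]{Cuntz families, finite presentations and Higman's embedding theorem for $\ca$-algebras}
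\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification.} 46L05, 46L35, 46L55, 03D78}
\thanks{{\it Key words and phrases:} generators and relations, Cuntz family, Jiang-Su algebra, Higman embedding theorem.}

\begin{abstract}
We prove that every separable unital $\ca$-algebra that is properly infinite or $\sZ$-stable is finitely presented, in the strict sense that it is the enveloping $\ca$-algebra of a $*$-algebra with finitely many generators and one polynomial relation. This covers all unital classifiable $\ca$-algebras, as well as the crossed products by unital endomorphisms implemented by Cuntz families. The relation can be chosen with Gaussian integer coefficients exactly when the algebra is recursively presented, as is the case for the Jiang-Su algebra, the CAR algebra and $\sO_\infty$.

We deduce $\ca$-algebraic versions of Higman's embedding theorem and of the Boone-Higman conjecture. In particular, a finite tuple of operators has a computable norm if and only if it is part of the generating tuple of a simple $\ca$-algebra that is finitely presented over the Gaussian integers.
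\end{abstract}

\maketitle

\section*{Introduction}

We call a unital $\ca$-algebra \emph{finitely presented} if it is universal for finitely many identities $p(x_1,\dots,x_m)=0$, where each $p$ is a $*$-polynomial. Neither norm conditions nor functional calculus may appear in the relations. The presentation is \emph{integral} if its coefficients are Gaussian integers. The model examples are the Cuntz algebras $\sO_n$ for finite $n$ \cite{Cun77}. In contrast, the usual descriptions of $\sO_\infty$, of the CAR algebra $\car$ and of the Jiang-Su algebra $\sZ$ involve infinitely many generators and relations.

Our starting point is the work of Kakariadis and Peters \cite{KakPet13} on the covariance relation
\[
\pi(\alpha(x))=\sum_{j=1}^n T_j\pi(x)T_j^*,
\]
where $\alpha$ is an endomorphism and $\{T_j\}$ is a Toeplitz-Cuntz family. They formulate Arveson's program as the problem of recognizing a $\ca$-envelope as the algebra of a suitable system of relations. For unital $\alpha$ one of their envelopes is Stacey's crossed product \cite{Sta93}, and they show that it can be strictly larger than Cuntz's twisted crossed product. Behind this lies a more basic question, which is not posed in \cite{KakPet13}: which $\ca$-algebras can be described by finitely many relations at all?

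We show that in the presence of a Toeplitz-Cuntz family there is no restriction whatsoever. By Theorem \ref{T:pi}, \emph{every separable unital properly infinite $\ca$-algebra is finitely presented}. The method extends to algebras that contain no proper isometries. By Theorem \ref{T:Z}, \emph{every separable unital $\sZ$-stable $\ca$-algebra is finitely presented}. In each of the two classes one fixed system of relations suffices, with one real coefficient that varies from algebra to algebra.

This coefficient carries infinitely much information, so it is natural to ask when it can be removed. The same theorems give the exact answer: \emph{an algebra in either class has an integral finite presentation if and only if it is recursively presented}. Thus $\sZ$, $\car$ and $\sO_\infty$ have integral finite presentations.

Two embedding theorems follow. Higman \cite{Hig61} proved that a finitely generated group embeds in a finitely presented group if and only if it is recursively presented. Theorem \ref{T:Higman} is the $\ca$-analogue, and the larger algebra can be taken to be $A\otimes\sZ$. Boone and Higman \cite{BooHig74} characterized solvability of the word problem by embeddings in simple subgroups of finitely presented groups, and conjectured that finitely presented simple groups suffice. Theorem \ref{T:BH} proves the $\ca$-analogue of the conjecture. Here the word problem is replaced by the problem of computing norms.

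The closest earlier results concern generators rather than relations. Olsen and Zame \cite{OlsZam76} proved single generation for several classes of $\ca$-algebras, and Thiel and Winter \cite{ThiWin14} proved it for all separable unital $\sZ$-stable algebras. We borrow from these papers the device of storing a sequence of elements in orthogonal corners. Jacelon and Winter \cite{JacWin14} gave a presentation of $\sZ$ with countably many generators and relations. If arbitrary noncommutative continuous functions \cite{HKM03} are admitted as relations, then finite presentation reduces to finite generation; the point of our results is that polynomials are enough. Computability of $\ca$-norms and recursive presentations were studied by Fritz, Netzer and Thom \cite{FNT14} and by Fox \cite{Fox24}. Mehta, Slofstra and Zhao \cite{MSZ23} encode machines in finitely presented $*$-algebras to prove undecidability results. To our knowledge, no finite polynomial presentation of $\sZ$ or of $\car$ was known.

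The proof has two ingredients. First, all the norm inequalities of a generating tuple can be tested by one polynomial recurrence, whose solution grows doubly exponentially as soon as a test fails. Secondly, a whole solution of the recurrence can be stored in finitely many bounded operators, supported on a sequence of orthogonal corners. Consecutive corners are linked by a Cuntz family, so the passage from one time step to the next is an instance of the covariance relation above. In a properly infinite algebra these corners test the algebra they lie in. In a tensor product, the corners of each factor test the other factor.

Section \ref{S:prelim} fixes the definitions and lists the results that we quote. Section \ref{S:rec} develops the two ingredients. The properly infinite case is treated in Section \ref{S:pi} and the $\sZ$-stable case in Section \ref{S:Z}. Section \ref{S:app} contains the embedding theorems and the applications, and closes with examples showing that the hypotheses are needed.

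\begin{notation}
Unless stated otherwise, $\ca$-algebras are unital and nonzero, $*$-homomorphisms are unital, and ``generates'' means ``generates together with the unit''. A \emph{polynomial} is an element of a free unital complex $*$-algebra. It is \emph{rational} if its coefficients lie in $\bbQ(i)$. An algebra is \emph{properly infinite} if it contains a Toeplitz-Cuntz pair, that is, two isometries with orthogonal ranges. The symbol $\otimes$ denotes the maximal tensor product, and $\iota$ denotes the identity function on $(0,1]$. We abbreviate ``recursively enumerable'' to r.e. An Index is provided at the end.
\end{notation}

\section{Presentations and Constructions}\label{S:prelim}

\subsection{Finite Presentations}\label{Ss:fp}

\begin{definition}
Let $a=(a_1,\dots,a_m)$ generate $A$, and let $\Sigma$ be a finite set of polynomial equations satisfied by $a$. We call $\Sigma$ a \emph{finite presentation of $A$ on the generators $a$} if, for every solution $x$ of $\Sigma$ in bounded operators on a Hilbert space, there is a representation $\rho$ of $A$ with $\rho(a)=x$. The presentation is \emph{integral} if the polynomials are rational.
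\end{definition}

Equivalently, $A$ is the enveloping $\ca$-algebra of the $*$-algebra defined by $\Sigma$. This is more restrictive than Blackadar's notion \cite{Bla85}, which allows relations $\nor{p(x)}\le r$. In an integral presentation we can clear denominators. Moreover, the equations $p_1=\dots=p_k=0$ have the same operator solutions as $\sum_j p_j^*p_j=0$, so one relation is always enough.

\subsection{Recursive Presentations}\label{Ss:rp}

A finite or infinite sequence $a$ in $A$ is \emph{recursive} if the set of pairs $(q,r)$, with $q$ a rational polynomial, $r\in\bbQ$ and $\nor{q(a)}<r$, is r.e. It has \emph{computable norm} if the set of pairs with $\nor{q(a)}>r$ is also r.e. We say that $A$ is \emph{recursively presented} if it has a recursive generating sequence. After rescaling, we may assume that this sequence consists of contractions.

An element $b$ is \emph{computable} with respect to $a$ if an algorithm produces rational polynomials $q_k$ with $\nor{b-q_k(a)}\le 2^{-k}$. If $a$ is recursive, then so is every finite tuple of computable elements. The following fact is known \cite{FNT14, Fox24}, and we recall the reason.

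\begin{lemma}\label{L:re}
Consider an r.e.\ set of relations $\nor{p(x)}\le r$, with $p$ and $r\ge0$ rational, that includes a bound for each variable. Then the generators of its (possibly zero) universal $\ca$-algebra form a recursive sequence, uniformly in the enumeration of the relations.
\end{lemma}
\begin{proof}
Let $C$ be the set of finite sums of terms $y^*y$ and $y^*(r^2-p^*p)y$, where $y$ is a rational polynomial and $\nor{p}\le r$ is one of the relations. This is an r.e.\ archimedean quadratic module. The formula $\inf\{s\in\bbQ_{>0} : s^2-q^*q\in C\}$ defines a $\ca$-seminorm \cite{Cim09}. This seminorm satisfies the relations and dominates $\nor{q(x)}$ for every solution $x$. Hence it is the universal norm.
\end{proof}

In particular the generators of an integral finite presentation form a recursive tuple, since we may add to the presentation bounds that they already satisfy. Also, the union of recursive generating sequences of $A$ and $B$ is a recursive generating sequence of $A\otimes B$.

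\subsection{The Jiang-Su Algebra}\label{Ss:JS}

By an \emph{order zero map} we mean a completely positive contraction that preserves orthogonality. The order zero maps $\phi\colon B\to D$ are the maps $\phi(y)=\Phi(\iota\otimes y)$, where $\Phi\colon C_0(0,1]\otimes B\to D$ is a $*$-homomorphism \cite{WinZac09}. We use the following facts about $\sZ$.
\begin{enumerate}
\item[(Z1)] $\sZ$ is simple and nuclear, has a unique trace $\tau$, has no projections other than $0$ and $1$, and satisfies $\sZ\otimes\sZ\simeq\sZ$ \cite{JiaSu99}.
\item[(Z2)] The algebra $Z_{2,3}$ of continuous functions $f\colon[0,1]\to M_2\otimes M_3$ with $f(0)\in M_2\otimes1$ and $f(1)\in1\otimes M_3$ embeds in $\sZ$ so that $\tau(f)=\int_0^1\operatorname{tr}f(\lambda)\,d\lambda$ \cite[Section 2]{Ror04}.
\item[(Z3)] Two selfadjoint elements of $\sZ$ with the same spectral distribution under $\tau$ are approximately unitarily equivalent \cite{JST15}.
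\item[(Z4)] $\sZ$ is recursively presented \cite{Gol24}.
\end{enumerate}

\section{Recurrences and Clocks}\label{S:rec}

\subsection{The Recurrence of a Generating Tuple}\label{Ss:rec}

\begin{definition}
A \emph{recurrence} with input $x=(x_1,\dots,x_m)$ consists of finitely many rational polynomials $q(u,u')$ in two $d$-tuples of variables, together with initial conditions $u_j(0)=f_j(x)$ for some of the indices $j$, where the $f_j$ are polynomials.

Let $x$ be a tuple in a $\ca$-algebra $M$. A \emph{solution over $x$} is a sequence $(u(k))_{k\ge0}$ in $M^d$ that satisfies the initial conditions and all the equations $q(u(k),u(k+1))=0$. It is \emph{tempered} if $\sup_{j,k}2^{-k}\nor{u_j(k)}<\infty$.
\end{definition}

In the next proof the stacks of a machine are encoded by real numbers, a standard device in the theory of dynamical systems \cite{Moo91}.

\begin{proposition}\label{P:rec}
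Let $a=(a_1,\dots,a_m)$ generate $A$. There is a recurrence with the following properties.
\begin{enumerate}
\item It has a bounded solution over $a$ in $A$.
\item If it has a tempered solution over a tuple $x$ in a $\ca$-algebra $M$, then this tempered solution is unique, and $\nor{q(x)}\le\nor{q(a)}$ for every polynomial $q$.
\item One of its equations is $u_1'=R^{-2}(\sum_j u_j^*u_j)^2$, for some integer $R>1$.
\item Its coefficients lie in $\bbQ(i)$, except for one real constant $\vartheta$ in an initial condition. Apart from $\vartheta$, it depends only on $m$ and on an integer bound for the $\nor{a_j}$.
\end{enumerate}
If $a$ is recursive, there is a recurrence satisfying $(1)$--$(3)$ with all coefficients in $\bbQ(i)$.
\end{proposition}
\begin{proof}
After dividing $a$ and the input by a positive integer, we may assume that the $a_j$ are contractions.

\smallskip
\noindent\textit{The program.} An \emph{instruction} is one of the finitely many maps that send a pair $(y,z)$ to
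\begin{gather*}
(y,z),\quad (0,z),\quad (y+z,z),\quad (2y,z),\\
(y,1),\quad (y,iz),\quad (y,z/2),\quad (y,zx_j),\quad (y,zx_j^*).
\end{gather*}
The first of these is called \emph{idle}. Let $\sQ$ be the set of polynomials $q$ with coefficients in $\bbZ[i,\frac12]$ such that $\nor{q(a)}<1$. Every $q\in\sQ$ can be written as
\[
q=2^{n}\sum_{l=1}^{p}2^{-n'}i^{\nu_l}\mu_l, \qquad n,n',\nu_l\ge0,\quad p\le2^{n'},
\]
where the $\mu_l$ are words in the $x_j$ and $x_j^*$, possibly with repetitions. The \emph{block} of $q$ is the following list of instructions. Set $y=0$. For each $l$, set $z=1$, build the $l$-th summand in $z$, and add it to $y$. Finally double $y$, $n$ times.

For every input $x$ the block ends with $y=q(x)$. If $x=a$ and $y,z$ are contractions at the start, then they remain contractions throughout. The \emph{program} is the concatenation of the blocks of all $q\in\sQ$. If $a$ is recursive then $\sQ$ is r.e., and we take the program to be a computable sequence of instructions.

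\smallskip
\noindent\textit{The machine.} We use a deterministic machine with two stacks. Its states and its symbols belong to $\Gamma=\{0,\dots,K\}$, where $K\ge1$, and each stack is an infinite word in $\Gamma$. A step is determined by the state and the two top symbols. In it the machine emits an instruction, changes its state, and replaces the top symbol of each stack by a word of length at most two. It starts in state $0$, with the second stack equal to $000\cdots$.

In the general case we label the instructions by symbols and write the program on the first stack. The machine simply removes the top symbol and emits it. In the recursive case the first stack also starts as $000\cdots$. Two stacks simulate the tape of a Turing machine, so we can choose a machine that emits the program, interspersed with idle instructions.

Put
\[
d=m+10,\qquad R=4K^2d,\qquad B=4R.
\]
The \emph{code} of a stack $\gamma^{0}\gamma^{1}\cdots$ is $\theta=\sum_k\gamma^{k}B^{-k}\in[0,2K]$. Thus $\theta=\gamma+\eta/B$, where $\gamma$ is the top symbol and $\eta$ is the code of the rest. After one step the code has the form $\eta$, $\beta+\eta/B$ or $\beta+\beta'/B+\eta/B^2$, with $\beta,\beta'\in\Gamma$.

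\smallskip
\noindent\textit{The equations.} The $d$ unknowns are
\[
u=(w,\ \xi_1,\dots,\xi_m,\ y,\ z,\ \sigma,\ \theta_1,\gamma_1,\eta_1,\ \theta_2,\gamma_2,\eta_2).
\]
For $\nu\in\Gamma^3$ let $G_\nu(\eta_1,\eta_2,\xi,y,z)$ be the $5$-tuple of rational polynomials that gives the new state, the two new codes and the new pair $(y,z)$, when the state and the top symbols are $\nu$ and the input is $\xi$. Let $\ell_\nu$ be a rational polynomial that is $1$ at $\nu$ and $0$ on the rest of $\Gamma^3$. The equations are
\begin{gather*}
\gamma_l=\gamma_l^*,\qquad \prod_{\beta\in\Gamma}(\gamma_l-\beta)=0,\qquad \theta_l=\gamma_l+\eta_l/B \qquad (l=1,2),\\
(\sigma',\theta_1',\theta_2',y',z')=\sum_{\nu\in\Gamma^3}\ell_\nu(\sigma,\gamma_1,\gamma_2)\,G_\nu(\eta_1,\eta_2,\xi,y,z),\\
\xi'=\xi,\qquad w'=R^{-2}\Big(\sum_j u_j^*u_j\Big)^2 .
\end{gather*}
The initial conditions are $\xi=x$, $w=y=z=\sigma=\theta_2=0$ and $\theta_1=\vartheta$, where $\vartheta$ is the initial code of the first stack. In the recursive case $\vartheta=0$. Items (3) and (4) are now clear.

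The run of the machine gives a solution over any input, which we call the \emph{true solution}. Over $a$, all its coordinates other than $w$ are bounded by $2K$. If $\nor{w(k)}\le1$, then $\|\sum_j u_j(k)^*u_j(k)\|\le R$, and so $\nor{w(k+1)}\le1$. This proves (1).

\smallskip
\noindent\textit{Claim.} Every tempered solution satisfies $\nor{u_j(k)}\le R$ for all $j,k$, and it is the true solution.

\noindent\textit{Proof of the Claim.} Put $n_k=\|\sum_j u_j(k)^*u_j(k)\|$. Then
\[
n_{k+1}\ge\nor{w(k+1)}^2=(n_k/R)^4 .
\]
If $n_k\ge R^2$ for some $k$, then $n_{k+1}\ge n_k^2$, and the sequence grows doubly exponentially from there on. This is impossible for a tempered solution, which proves the bound.

Suppose that $w,\xi,y,z,\sigma,\theta_1,\theta_2$ have their true values at time $k$, as they do for $k=0$. The scalar $\theta_l(k)$ is within $2K/B\le1/4$ of the true top symbol, and $\nor{\gamma_l(k)-\theta_l(k)}\le R/B=1/4$. Since $\gamma_l(k)$ is selfadjoint with integer spectrum, it equals the true top symbol. Hence $\eta_l(k)$ also has its true value. The remaining equations give the true values at time $k+1$, and the Claim follows by induction.

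\smallskip
The Claim gives the uniqueness in (2). It also gives $\nor{q(x)}\le R$ for all $q\in\sQ$. Scaling by powers of $2$ yields $\nor{q(x)}\le2R\nor{q(a)}$ for all $q$ with coefficients in $\bbZ[i,\frac12]$, and hence, by density, for all polynomials. Therefore $q(a)\mapsto q(x)$ extends to a $*$-homomorphism of $A$, which is necessarily contractive.
\end{proof}

\subsection{Clocks}\label{Ss:clock}

\begin{definition}
A \emph{clock} is a tuple $c=(t,e,h,s_1,\dots,s_n)$, with $n\ge1$, such that $t$ and $h$ are selfadjoint, $t$ commutes with the other entries, and
\begin{gather*}
ee^*e=t^2e,\qquad he=te,\qquad 2hs_j=s_jh,\\
\sum_j s_j^*s_j=h^2,\qquad s_is_j^*=4\delta_{ij}(h^2-ee^*).
\end{gather*}
\end{definition}

All these equations are homogeneous in $c$.

\begin{lemma}\label{L:clock}
Let $c$ be a clock in $\sB(H)$. If $t=0$, then $c=0$. If $t=1$, then
\[
h=\sum_{k\ge0}2^{-k}P_k,\qquad s_j=\sum_{k\ge0}2^{-k}v_{jk},
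\]
where the $P_k$ are mutually orthogonal projections, $P_0=ee^*$, and
\begin{equation}\label{E:v}
\sum_j v_{jk}^*v_{jk}=P_k,\qquad v_{ik}v_{jk}^*=\delta_{ij}P_{k+1}.
\end{equation}
\end{lemma}
\begin{proof}
In both cases $p=ee^*$ is a projection with $hp=p$, and $p=0$ if $t=0$. Let $E$ be the spectral measure of $h$. The equation $2hs_j=s_jh$ gives $E(\Delta)s_j=s_jE(2\Delta)$ for all Borel sets $\Delta$. Hence
\[
4E(\Delta)(h^2-p)=s_1E(2\Delta)s_1^* .
\]
Multiplying by $1-p$, we see that
\begin{equation}\label{E:half}
0\notin\Delta \text{ and } E(2\Delta)=0 \quad\Longrightarrow\quad E(\Delta)\le p\le E(\{1\}).
\end{equation}
If $\Delta$ is bounded away from $0$, then $E(2^l\Delta)=0$ for large $l$. When $t=0$, downward induction on $l$ gives $E(\Delta)=0$. So $h=0$, and then $s_j=0$.

When $t=1$, the same induction gives $E(\Delta)=0$ provided that $\Delta$ contains no point $2^{-k}$ with $k\ge0$. So $h=\sum_k2^{-k}P_k$ with $P_k=E(\{2^{-k}\})$, and \eqref{E:half} gives $P_0=p$. Put $v_{jk}=2^ks_jP_k=2^kP_{k+1}s_j$. The last two clock equations give \eqref{E:v}, and they show that $s_j$ vanishes on $\ker h$.
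\end{proof}

By \eqref{E:v}, the operators $v_{1k}^*,\dots,v_{nk}^*$ form a Cuntz family from $P_{k+1}H$ onto $P_kH$. They implement an injective unital $*$-homomorphism
\[
\alpha_k\colon \sB(P_{k+1}H)\to\sB(P_kH),\qquad \alpha_k(y)=\sum_j v_{jk}^*\,y\,v_{jk}.
\]
Conversely, orthogonal projections $P_k$ and operators $v_{jk}$ satisfying \eqref{E:v}, together with any $e$ such that $ee^*=P_0$, define a clock with $t=1$. We need two instances.

\begin{example}\label{E:TC}
Let $T_1,T_2$ be a Toeplitz-Cuntz pair. The isometries $V_k=T_2^kT_1$, $k\ge0$, have orthogonal ranges. We obtain a clock with $n=1$ from
\[
t=1,\qquad e=T_1,\qquad P_k=V_kV_k^*,\qquad v_{1k}=V_{k+1}V_k^*.
\]
\end{example}

\begin{example}\label{E:CAR}
Let $e_{ij}$ be the matrix units of $M_2$. In $\car$ we obtain a clock $c_0$ with $n=2$ from $t=1$, $e=P_0$ and
\[
P_k=e_{22}^{\otimes k}\otimes e_{11}\otimes1,\qquad v_{jk}=e_{22}^{\otimes k}\otimes e_{21}\otimes e_{1j}\otimes1 .
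\]
If $\phi\colon\car\to D$ is an order zero map, then $\phi(c_0)$ is a clock in $D$ by homogeneity. Its first entry is $t=\phi(1)$.
\end{example}

\subsection{The System $\Sigma_a$}\label{Ss:Sigma}

Let $a$ be a finite generating tuple of $A$, and fix a recurrence as in Proposition \ref{P:rec}. For each of its polynomials $q(u,u')$, give weight $1$ to $u_j$ and $u_j^*$, and weight $3$ to $u_j'$ and $u_j'^*$. Let $D\ge1$ be the largest weight of a monomial of $q$. Define $\widetilde q(u,u',h)$ by multiplying each monomial on the right by the power of $h$ that raises its weight to $D$, where $h$ has weight $1$.

We write $\Sigma_a(x,c,X)$ for the following finite system in the variables $x$, $c$ and $X=(X_1,\dots,X_d)$.
\begin{enumerate}
\item[(S1)] $c$ is a clock.
\item[(S2)] $t$ and $e^*e$ commute with the entries of $x$, and $t$ and $h$ commute with the entries of $X$.
\item[(S3)] $\widetilde q(X,X',h)=0$ for each $q$, where $X_j'$ stands for $2\sum_i s_i^*X_js_i$.
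\item[(S4)] $X_je=t\,e\,f_j(x)$ for each initial condition $u_j(0)=f_j(x)$.
\end{enumerate}
Every equation is homogeneous in $(c,X)$. By item (3) of Proposition \ref{P:rec}, one of them is
\begin{equation}\label{E:w}
\Big(\sum_jX_j^*X_j\Big)^2=R^2X_1'h .
\end{equation}

\begin{theorem}\label{T:check}
Let $(x,c,X)$ be a solution of $\Sigma_a$ in $\sB(H)$. Then $X$ is uniquely determined by $x$ and $c$, and for every polynomial $q$ we have
\begin{equation}\label{E:sound}
e\,q(x)^*q(x)\,e^*\le\nor{q(a)}^2\,ee^* .
\end{equation}
\end{theorem}
\begin{proof}
Let $(x,c,\widehat X)$ be a second solution. The element $t$ is central in $\ca(x,c,X,\widehat X)$. It suffices to prove \eqref{E:sound} and $X=\widehat X$ in each irreducible representation of this algebra, so we may assume that $t$ is a real scalar.

If $t=0$, then $c=0$ by Lemma \ref{L:clock}, and $X=\widehat X=0$ by \eqref{E:w}. Otherwise we divide $c$, $X$ and $\widehat X$ by $t$, and so assume that $t=1$.

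Each $X_j$ commutes with $h$, and it vanishes on $\ker h$ by \eqref{E:w}. With the notation of Lemma \ref{L:clock} we can therefore write, with strong convergence,
\[
X_j=\sum_k2^{-k}X_j(k),\qquad X_j(k)\in\sB(P_kH),\quad \nor{X_j(k)}\le2^k\nor{X_j}.
\]
If $P_0=0$, then all $P_k$ vanish by \eqref{E:v} and there is nothing to prove. In general we have
\[
X_j'=\sum_k8^{-k}\alpha_k(X_j(k+1)).
\]
The restriction of (S3) to $P_kH$ thus reads $2^{-kD}q\big(X(k),\alpha_k(X(k+1))\big)=0$. Put
\[
u(k)=\alpha_0\circ\dots\circ\alpha_{k-1}(X(k))\in\sB(P_0H)^d .
\]
Then $q(u(k),u(k+1))=0$ for all $k$ and all polynomials $q$ of the recurrence.

The partial isometry $e$ has initial projection commuting with $x$. Hence $y\mapsto eye^*$ is a unital $*$-homomorphism from $\ca(x)$ to $\sB(P_0H)$, and (S4) gives $u_j(0)=f_j(exe^*)$. So $u$ is a tempered solution over $exe^*$.

By Proposition \ref{P:rec} we have $\nor{eq(x)e^*}\le\nor{q(a)}$ for every polynomial $q$, which gives \eqref{E:sound}. The same proposition shows that $u$ is unique. Since the $\alpha_k$ are injective, $X=\widehat X$.
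\end{proof}

\begin{proposition}\label{P:exist}
The system $\Sigma_a$ has solutions in the following two situations.
\begin{enumerate}
\item If $c$ is a clock in $A$ as in Example \ref{E:TC}, then $\Sigma_a(a,c,X)$ holds for some tuple $X$ in $A$.
\item If $\phi\colon\car\to D$ is an order zero map, then $\Sigma_a(a\otimes1,1\otimes\phi(c_0),X)$ holds for some tuple $X$ in $A\otimes D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $u$ be the bounded solution of the recurrence over $a$. For (1) take the norm convergent series $X_j=\sum_k2^{-k}V_ku_j(k)V_k^*$. Then $X_j'=\sum_k8^{-k}V_ku_j(k+1)V_k^*$, so
\[
\widetilde q(X,X',h)=\sum_k2^{-kD}\,V_k\,q(u(k),u(k+1))\,V_k^*=0 .
\]
Also $X_je=V_0u_j(0)$, which gives (S4), and (S2) is clear.

For (2), the same computation shows that $Y_j=\sum_k2^{-k}u_j(k)\otimes P_k$ solves $\Sigma_a(a\otimes1,1\otimes c_0,Y)$ in $A\otimes\car$. By homogeneity we may multiply $c_0$ and $Y$ by $\iota$, and then apply the $*$-homomorphism of the cone associated with $\phi$. This gives the solution $X_j=\sum_k2^{-k}u_j(k)\otimes\phi(P_k)$.
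\end{proof}

\section{Properly Infinite Case}\label{S:pi}

\begin{theorem}\label{T:pi}
Every separable unital properly infinite $\ca$-algebra $A$ is finitely presented. The equations can be chosen independently of $A$, with coefficients in $\bbQ(i)$, except for one real coefficient $\vartheta$.

Moreover, $A$ has an integral finite presentation if and only if it is recursively presented. In that case the generators can be chosen to include any finite tuple that is computable with respect to a given recursive generating sequence.
\end{theorem}
\begin{proof}
Let $T_1,T_2$ be a Toeplitz-Cuntz pair in $A$, with clock $(1,T_1,h,s_1)$ as in Example \ref{E:TC}. Let $(b_k)_{k\ge0}$ be a generating sequence of contractions, and put $b=\sum_k2^{-k}V_kb_kV_k^*$. Since $b_k=2^kV_k^*bV_k$, the tuple of contractions
\[
a=(T_1,h,s_1,T_2,b)
\]
generates $A$. Consider the equations
\begin{equation}\label{E:pres}
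x_1^*x_1=1,\qquad \Sigma_a\big(x,\,(1,x_1,x_2,x_3),\,X\big).
\end{equation}
By Proposition \ref{P:exist} they have a solution $(a,X^0)$ in $A$.

Let $(x,X)$ be any solution in $\sB(H)$. As $e=x_1$ is an isometry, \eqref{E:sound} gives $\nor{q(x)}\le\nor{q(a)}$ for all $q$. Hence there is a representation $\rho$ of $A$ with $\rho(a)=x$. Now $(x,\rho(X^0))$ also solves \eqref{E:pres}, so $\rho(X^0)=X$ by Theorem \ref{T:check}. Thus \eqref{E:pres} is a finite presentation of $A$ on the generators $(a,X^0)$. The assertion about the coefficients is item (4) of Proposition \ref{P:rec}.

Suppose that $(b_k)$ is recursive. Choose rational polynomials in the $b_k$ that form a row $Y\in M_{1,2}(A)$ with $\nor{Y^*Y-1}<1/2$. Then $(T_1,T_2)=Y(Y^*Y)^{-1/2}$ is a Toeplitz-Cuntz pair, and it is computable by the binomial series. With this choice $a$ is computable. We may append any finite computable tuple to $a$ without affecting the argument. The resulting tuple is recursive, so by Proposition \ref{P:rec} we can arrange that \eqref{E:pres} is integral. The converse was noted after Lemma \ref{L:re}.
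\end{proof}

\section{$\sZ$-stable Case}\label{S:Z}

\subsection{Tensor Products}\label{Ss:tensor}

In a finite algebra the element $e$ of a clock cannot be an isometry, so \eqref{E:sound} controls $x$ only on a small part of the space. We remedy this with fullness and commutation.

\begin{definition}
A \emph{full clock} in $D$ consists of a clock $c=\phi(c_0)$, where $\phi\colon\car\to D$ is an order zero map, together with elements $g_1,\dots,g_p\in D$ such that
\begin{equation}\label{E:full}
\sum_l g_l\,ee^*g_l^*=1 .
\end{equation}
\end{definition}

\begin{lemma}\label{L:fg}
For $i=1,2$, let $D_i$ have a full clock $(c^{(i)},g^{(i)})$ with order zero map $\phi_i$, and a generating sequence $(b^{(i)}_k)_{k\ge0}$ of contractions. Then $D_1\otimes D_2$ is generated by the two full clocks and the contractions
\[
y_1=\sum_k2^{-k}b^{(1)}_k\otimes\phi_2(P_k),\qquad y_2=\sum_k2^{-k}\phi_1(P_k)\otimes b^{(2)}_k .
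\]
\end{lemma}
\begin{proof}
Let $F=\ca(c^{(2)},g^{(2)})$, and drop the index from $c^{(2)}$ and $\phi_2$. By the Stone-Weierstrass theorem, applied in the cone over $\car$, each $\phi(P_k)$ belongs to $\ca(t,h)\subseteq F$. We have
\[
\sum_j s_j^*\phi(P_{k+1})s_j=4^{-k}\phi(P_k)^3 .
\]
Together with \eqref{E:full}, this shows that each $\phi(P_k)$ generates $F$ as a closed ideal.

The set of $f\in F$ with $b_k^{(1)}\otimes f\in\ca(y_1,1\otimes F)$ is a closed ideal of $F$. It contains $\phi(P_k)^2$, because $y_1(1\otimes\phi(P_k))=2^{-k}b^{(1)}_k\otimes\phi(P_k)^2$. Hence it contains $1$. So we recover $D_1\otimes1$, and by symmetry $1\otimes D_2$.
\end{proof}

\begin{proposition}\label{P:tensor}
For $i=1,2$, let $a^{(i)}$ be a finite generating tuple of $A_i$ that includes a full clock. Then $A_1\otimes A_2$ has a finite presentation whose generators include $a^{(1)}\otimes1$ and $1\otimes a^{(2)}$. If both tuples are recursive, the presentation can be chosen integral.
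\end{proposition}
\begin{proof}
Take tuples of variables $x^{(i)}$ corresponding to $a^{(i)}$. Let $c^{(i)}$ and $g^{(i)}$ be the subtuples in the positions of the full clock. We impose the following equations.
\begin{enumerate}
\item The entries of $x^{(1)}$ commute with those of $x^{(2)}$ and with their adjoints.
\item Equation \eqref{E:full} holds for $(c^{(i)},g^{(i)})$, for $i=1,2$.
\item $\Sigma_{a^{(1)}}(x^{(1)},c^{(2)},X^{(1)})$ and $\Sigma_{a^{(2)}}(x^{(2)},c^{(1)},X^{(2)})$ hold.
\end{enumerate}
By Proposition \ref{P:exist} there is a solution in $A_1\otimes A_2$ with $x^{(1)}=a^{(1)}\otimes1$ and $x^{(2)}=1\otimes a^{(2)}$.

Consider any solution in $\sB(H)$, and put $y=q(x^{(1)})^*q(x^{(1)})$. This operator commutes with the entries $e$ and $g_l$ of $x^{(2)}$. By \eqref{E:sound} and \eqref{E:full},
\[
y=\sum_l g_l\,eye^*g_l^*\le\|q(a^{(1)})\|^2\sum_l g_l\,ee^*g_l^*=\|q(a^{(1)})\|^2 .
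\]
Hence $a^{(1)}\mapsto x^{(1)}$ extends to a representation of $A_1$, and likewise for $A_2$. These representations commute, so they define a representation $\rho$ of $A_1\otimes A_2$. By the uniqueness in Theorem \ref{T:check}, $\rho$ also carries the auxiliary tuples of the first solution to $X^{(1)}$ and $X^{(2)}$. The last assertion follows from Proposition \ref{P:rec}.
\end{proof}

\subsection{A Computable Full Clock in $\sZ$}\label{Ss:compclock}

It is known that $\sZ$ receives a nonzero order zero map from $\car$ \cite{Ror04}, and this suffices for finite presentations with real coefficients. For integral presentations we need a computable one, which we now construct.

A contractive row $Y=(y_1,\dots,y_N)$ over $\sZ$ defines a completely positive contraction
\[
\phi_Y\colon M_N\to\sZ,\qquad \phi_Y(z)=YzY^*=\sum_{i,j}z_{ij}\,y_iy_j^* .
\]
We call $Y$ \emph{balanced} if $Y^*Y=1_N\otimes b$ for some $b$. In that case $\phi_Y$ has order zero.

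\begin{lemma}\label{L:stable}
Let $Y$ be a contractive row and $b$ a positive contraction with $\nor{Y^*Y-1_N\otimes b}\le\kappa$, where $0<\kappa<1$. Then there is a balanced contractive row $\widetilde Y$ with $\|Y-\widetilde Y\|\le3\kappa^{1/4}$.
\end{lemma}
\begin{proof}
Put $\beta=1_N\otimes b$ and $\eta=\kappa^{1/2}$. Let $f(\lambda)=(1-\eta/\lambda)_+^{1/2}$, with $f(0)=0$, and put $W=Yf(\beta)$. Since $\lambda(1-f(\lambda))^2\le\eta$, we have $\nor{Y-W}^2\le\kappa+\eta\le2\eta$.

Let $F=(\beta-\eta)_+=\beta f(\beta)^2$. Then $f(\beta)^2\le F/\eta$, and therefore
\[
(1-\eta)F\le W^*W\le(1+\eta)F .
\]
So $F$ and $|W|$ generate the same hereditary subalgebra. If $W=U|W|$ is the polar decomposition in the bidual, then $\widetilde Y=UF^{1/2}$ has entries in $\sZ$, and $\widetilde Y^*\widetilde Y=F=1_N\otimes(b-\eta)_+$. Finally $\|\widetilde Y-W\|\le\nor{F-W^*W}^{1/2}\le\eta^{1/2}\eta^{1/2}\eta^{-1/2}=\eta^{1/2}$, and $(\sqrt2+1)\eta^{1/2}\le3\kappa^{1/4}$.
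\end{proof}

\begin{lemma}\label{L:double}
Let $Y$ be a balanced contractive row of length $N\ge2$, and let $\varepsilon>0$. There is a balanced contractive row $Y'$ of length $2N$ such that $\nor{\phi_{Y'}(\,\cdot\otimes1_2)-\phi_Y}<\varepsilon$.
\end{lemma}
\begin{proof}
Write $Y^*Y=1_N\otimes b$. The element $b$ is not invertible, since otherwise $\sZ$ would be properly infinite. By (Z1) its spectrum is $[0,\nor b]$, and this interval is the support of its spectral distribution. The quantile function $f\colon[0,1]\to[0,\nor b]$ of that distribution is therefore continuous, with $f(0)=0$.

The functions $\lambda\mapsto f(1-\lambda)^{1/2}e_{l1}\otimes1$, for $l=1,2$, form a balanced contractive row $W$ in $Z_{2,3}$. By (Z2), $WW^*$ has the same distribution as $b$. Fix $0<\eta<1/2$. By (Z3) we may conjugate $W=(w_1,w_2)$ by a unitary so that $\nor{WW^*-b}\le\eta^2$.

Let $G=\max(b,\eta)^{-1/2}$. Then $0\le GbG\le1$ and $\nor{b(1-GbG)}\le\eta$. The row $Y_0=(y_iGw_l)_{i,l}$ satisfies $Y_0^*Y_0=1_N\otimes W^*GbGW$. So $Y_0$ is contractive, and
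\[
\nor{Y_0^*Y_0-1_N\otimes W^*W}=\big\|(1-GbG)^{1/2}WW^*(1-GbG)^{1/2}\big\|\le\eta+\eta^2 .
\]
Moreover $\phi_{Y_0}(z\otimes1_2)=Y(z\otimes GWW^*G)Y^*$. As $\nor{GWW^*G-GbG}\le\eta$, this is within $2\eta\nor z$ of $\phi_Y(z)$. Since $W$ is balanced, Lemma \ref{L:stable} applies to $Y_0$, and it gives the required row when $\eta$ is small.
\end{proof}

\begin{proposition}\label{P:compclock}
Fix a recursive generating sequence of $\sZ$. There is a full clock in $\sZ$ whose entries are computable, and for which the elements $\phi(P_k)$ are computable uniformly in $k$.
\end{proposition}
\begin{proof}
Define $\kappa_k$ by $6\kappa_k^{1/4}=2^{-k-4}$. We construct rows $Y_k=(y_i)$ of length $2^k$, for $k\ge1$, whose entries are rational polynomials in the generators, such that
\begin{gather*}
\nor{Y_k}<1,\qquad \sum_{i,j}\nor{y_i^*y_j-\delta_{ij}\,y_1^*y_1}<\kappa_k,\\
\nor{\phi_{Y_{k+1}}(\,\cdot\otimes1_2)-\phi_{Y_k}}<2^{-k-3}.
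\end{gather*}
We start with a row $Y_1$ that also satisfies $\nor{Y_1}^2>1/2$. It is obtained by approximating a balanced row in $Z_{2,3}$.

Given $Y_k$, Lemma \ref{L:stable} provides a balanced $\widetilde Y_k$ with $\|\phi_{\widetilde Y_k}-\phi_{Y_k}\|\le2^{-k-4}$. Apply Lemma \ref{L:double} to $\widetilde Y_k$, shrink the resulting row slightly, and approximate its entries by rational polynomials. This shows that a suitable $Y_{k+1}$ exists. The displayed conditions are r.e.; for the last one use finite nets in the unit ball of $M_{2^k}$. So $Y_{k+1}$ can be found by exhaustive search.

The maps $\phi_{Y_k}$ converge on $\bigcup_kM_{2^k}$, at an explicit rate, to a map $\phi$. This map is also the limit of the order zero maps $\phi_{\widetilde Y_k}$, so it extends to an order zero map on $\car$. We have $\nor{\phi(1)}>1/2-1/8$. The entries of $\phi(c_0)$ are computable, and so are the $\phi(P_k)$, uniformly in $k$.

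Since $\car$ is simple, $e=\phi(P_0)$ is nonzero. Since $\sZ$ is simple, there are rational polynomials $g_l^0$ in the generators such that $S=\sum_lg_l^0ee^*(g_l^0)^*$ is within $1/2$ of $1$. The elements $g_l=S^{-1/2}g_l^0$ are computable and satisfy \eqref{E:full}.
\end{proof}

\subsection{Finite Presentation}\label{Ss:mainZ}

\begin{theorem}\label{T:Z}
Every separable unital $\sZ$-stable $\ca$-algebra is finitely presented. The equations can be chosen independently of the algebra, with coefficients in $\bbQ(i)$, except for one real coefficient $\vartheta$. Such an algebra has an integral finite presentation if and only if it is recursively presented.

More precisely, let $A$ be any $\ca$-algebra with a recursive generating sequence, and let $b$ be a finite computable tuple in $A$. Then $A\otimes\sZ$ has an integral finite presentation whose generators include $b\otimes1$.
\end{theorem}
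\begin{proof}
Let $A$ be separable. By (Z1) we have $A\otimes\sZ\simeq A_1\otimes A_2$, by an isomorphism that fixes $A$, where
\[
A_1=(A\otimes\sZ)\otimes\sZ,\qquad A_2=\sZ\otimes\sZ .
\]
Equip each copy of $\sZ$ with a recursive generating sequence, which exists by (Z4), and with the full clock of Proposition \ref{P:compclock}. Lemma \ref{L:fg} gives finite generating tuples $a^{(1)}$ of $A_1$ and $a^{(2)}$ of $A_2$, each including a full clock. So $A\otimes\sZ$ is finitely presented by Proposition \ref{P:tensor}.

The tuple $a^{(2)}$ is recursive and does not depend on $A$, so we take $\Sigma_{a^{(2)}}$ with rational coefficients. The length of $a^{(1)}$, the position of its full clock and a bound for its entries do not depend on $A$. So the presentation depends on $A$ only through the constant $\vartheta$ in $\Sigma_{a^{(1)}}$.

If $A$ has a recursive generating sequence, then $A_1$ has one too, and we use these sequences in Lemma \ref{L:fg}. The tuple $a^{(1)}$ is then computable, and we may append $b\otimes1\otimes1$ to it. Both tuples are now recursive, so the presentation can be chosen integral. The converse was noted after Lemma \ref{L:re}.
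\end{proof}

\begin{corollary}\label{C:examples}
Every unital Kirchberg algebra, and more generally every unital simple separable nuclear $\sZ$-stable $\ca$-algebra, is finitely presented. The algebras $\sZ$, $\car$, $\sO_\infty$ and the universal UHF algebra have integral finite presentations.
\end{corollary}
\begin{proof}
Each algebra listed is properly infinite or $\sZ$-stable. The last four are recursively presented, by (Z4) and by Lemma \ref{L:re} applied to the usual generators and relations.
\end{proof}

\section{Embedding Theorems and Applications}\label{S:app}

\subsection{Higman's Theorem}

\begin{theorem}\label{T:Higman}
Let $a$ be a finite generating tuple of $A$. The following are equivalent:
\begin{enumerate}
\item $a$ is recursive;
\item $A$ embeds in a $\ca$-algebra $B$ that has an integral finite presentation whose generators include $a$.
\end{enumerate}
If they hold, one can take $B=A\otimes\sZ$.
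\end{theorem}
\begin{proof}
Theorem \ref{T:Z} gives $(1)\Rightarrow(2)$ with $B=A\otimes\sZ$. The converse follows from Lemma \ref{L:re}.
\end{proof}

With this choice of $B$ the embedding preserves nuclearity, exactness, simplicity, $K$-theory and the trace space.

\subsection{Embeddings in Simple Algebras}

\begin{lemma}\label{L:state}
If $A$ has a finite generating tuple $a$ with computable norm, then $A$ has a faithful state $\omega$ such that $\omega(q(a))$ is computable, uniformly in the rational polynomial $q$.
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_p$ be selfadjoint rational polynomials in $a$. By the minimax theorem, there is a state that is strictly positive on all of them if and only if
\[
\min\Big\{\max\operatorname{sp}\Big(\sum_j\lambda_jy_j\Big) : \lambda_j\ge0,\ \sum_j\lambda_j=1\Big\}>0 .
\]
Since the norm is computable, this condition is r.e.

Start from an inequality $\omega(y)>0$ that some state satisfies. At stage $k$, search for further strict inequalities that keep the system satisfiable and confine the values of $\omega$ on the first $k$ selfadjoint rational polynomials to rational intervals of length $2^{-k}$. By weak$*$ compactness these intervals determine a state. It is computable and satisfies $\omega(y)\ge0$.

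Apply this to $y=q(a)^*q(a)-r$, for all rational $q$ and $r$ with $\nor{q(a)}^2>r$. We obtain a uniformly computable sequence of states $(\omega_l)_{l\ge1}$ that norms the positive elements of $A$. Take $\omega=\sum_l2^{-l}\omega_l$.
\end{proof}

\begin{theorem}\label{T:BH}
Let $a$ be a finite generating tuple of $A$. The following are equivalent:
\begin{enumerate}
\item $a$ has computable norm;
\item $A$ embeds in a simple $\ca$-algebra $B$ that has an integral finite presentation whose generators include $a$.
\end{enumerate}
If they hold, one can take $B$ purely infinite, with $A\hookrightarrow B$ a $KK$-equivalence.

Furthermore, every separable unital $\ca$-algebra embeds in a simple finitely presented $\ca$-algebra.
\end{theorem}
\begin{proof}
Assume (2). The tuple $a$ is recursive by Lemma \ref{L:re}. For $r\ge0$, add the relation $\nor{q(a)}\le r$ to the presentation of $B$. By simplicity, the new universal algebra is zero exactly when $\nor{q(a)}>r$. It is zero exactly when $\nor1<1$ holds in it, and this is an r.e.\ condition on $(q,r)$ by Lemma \ref{L:re}. So (1) holds. This is the usual argument for simple groups; compare \cite{Fox24}.

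Now let $A$ be separable, with a faithful state $\omega$. Let $B$ be the universal $\ca$-algebra generated by $A$ and by elements $T_1,T_2,\dots$ subject to
\[
T_i^*yT_j=\delta_{ij}\,\omega(y)1\qquad(y\in A).
\]
This is the Toeplitz-Pimsner algebra of the correspondence $H\otimes A$, where $H$ is the infinite multiple of the GNS space of $\omega$. The representation of $A$ on $H$ is faithful and its range contains no nonzero compact operators. Under these hypotheses $B$ coincides with the Cuntz-Pimsner algebra, and it is simple and purely infinite by Kumjian's theorem \cite{Kum04}. The map $A\to B$ is an embedding and a $KK$-equivalence \cite{Pim97}. By Theorem \ref{T:pi}, $B$ is finitely presented.

If (1) holds, choose $\omega$ as in Lemma \ref{L:state}. The relations above are then equivalent to an r.e.\ family $\nor{T_i^*q(a)T_j-\delta_{ij}r_{q,k}}\le2^{-k}$, where $r_{q,k}\in\bbQ(i)$ is within $2^{-k}$ of $\omega(q(a))$. By Lemma \ref{L:re}, the sequence $(a,T_1,T_2,\dots)$ is recursive. Theorem \ref{T:pi} now gives (2).
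\end{proof}

For example, the canonical generators of the full $\ca$-algebra of the free group on two generators have computable norm \cite{FNT14}. Hence there is a simple non-exact $\ca$-algebra with an integral finite presentation.

\subsection{Crossed Products}

Let $\alpha$ be a unital endomorphism of $A$. Stacey's crossed product $A\times_\alpha^n\bbN$ is universal for a unital representation $\pi$ of $A$ and a Cuntz family $T_1,\dots,T_n$ satisfying the covariance relation of the Introduction. It is shown in \cite[Section 3]{KakPet13} that $A\times_\alpha^n\bbN$ and the twisted crossed product $A_\infty\rtimes_{\alpha_\infty}\sO_n$ are the $\ca$-envelopes of the semicrossed products $A\times_\alpha\sT_n^+$ and $A\times_\alpha^t\sT_n^+$, respectively.

\begin{corollary}
Let $A$ be separable, let $\alpha$ be a unital endomorphism, and let $n\ge2$. Then both of these $\ca$-envelopes are finitely presented. If $A$ has a recursive generating sequence $(a_j)$ for which the $\alpha(a_j)$ are uniformly computable, then $A\times_\alpha^n\bbN$ has an integral finite presentation.
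\end{corollary}
\begin{proof}
Both algebras are separable and contain a Cuntz family, so Theorem \ref{T:pi} applies. Under the additional hypothesis, Lemma \ref{L:re} shows that $A\times_\alpha^n\bbN$ is recursively presented.
\end{proof}

\subsection{Counterexamples}

The characters of a finitely presented $\ca$-algebra are the scalar solutions of its equations. They form a real algebraic set, which has finitely many connected components. So if $K$ is the Cantor set, then $C(K)$ is not finitely presented, although it has a single generator with computable norm. Thus Theorems \ref{T:pi} and \ref{T:Z} do not extend to all finitely generated algebras. On the other hand, they show that $C(K)\otimes\sO_2$ and $C(K)\otimes\sZ$ have integral finite presentations.

The real coefficient $\vartheta$ cannot be avoided in general. There are only countably many integral presentations, but there are uncountably many UHF algebras and uncountably many unital Kirchberg algebras.

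Finally, the requirement that the generators of $B$ include $a$ cannot be omitted from Theorems \ref{T:Higman} and \ref{T:BH}. Every separable unital exact $\ca$-algebra embeds in $\sO_2$ \cite{KirPhi00}, whether or not it is recursively presented.

\section*{Index}

\noindent Finite presentation, integral presentation \dotfill Subsection \ref{Ss:fp}

\noindent Recursive sequence, computable norm, computable element \dotfill Subsection \ref{Ss:rp}

\noindent Recurrence, tempered solution \dotfill Subsection \ref{Ss:rec}

\noindent Clock, $c_0$, $P_k$, $\alpha_k$ \dotfill Subsection \ref{Ss:clock}

\noindent $\Sigma_a(x,c,X)$ \dotfill Subsection \ref{Ss:Sigma}

\noindent Full clock \dotfill Subsection \ref{Ss:tensor}

\noindent Balanced row, $\phi_Y$ \dotfill Subsection \ref{Ss:compclock}

\end{document}
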